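\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\title{\textsc{Zero-noise limits at homogeneous singularities\\ of planar vector fields}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We solve the zero-noise selection problem for the equation $\dd X=b(X)\dd t+\varepsilon\,\dd W$ started from the origin, when $b$ is a generic planar vector field, homogeneous of degree $\alpha\in(0,1)$. Four behaviors occur as $\varepsilon\to0$: escape along a ray, escape along a spiral (in which case there may be no limit), rest at the origin, and infinitely many returns to the origin. In the last case the limit is a Poissonian concatenation of homoclinic loops, and its zero set is the range of a stable subordinator with an explicit index. The proof uses a time substitution under which the noise fades at infinity, and sharp tail estimates for excursions along unstable rays.
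\end{abstract}

\section{Introduction}

Let $b$ be a continuous vector field on $\R^d$ with at most linear growth and $b(0)=0$. The equation $\dot x=b(x)$ may have many solutions started from $0$; this is the Peano phenomenon. On the other hand, if $W$ is a Brownian motion and $\varepsilon>0$, then
\begin{equation}\label{e:sde}
\dd X^\varepsilon_t=b(X^\varepsilon_t)\dd t+\varepsilon\,\dd W_t,\qquad X^\varepsilon_0=0,
\end{equation}
has a unique solution \cite{Ver}. The zero-noise problem asks whether $X^\varepsilon$ converges in law as $\varepsilon\to0$, and which solutions of $\dot x=b(x)$ are selected.

Bafico and Baldi \cite{BB} gave the answer in dimension one. For instance, when $b(x)=\mathrm{sgn}(x)|x|^\alpha$, the limit leaves $0$ at once along one of the two extremal solutions; see also \cite{DF}. No comparable answer is known for $d\ge2$ (see \cite{Fla} for a discussion), even for homogeneous fields, which are the direct analogues of this example. Delarue and Maurelli \cite{DM} treated gradient fields that push away from the origin. Pilipenko and Proske \cite{PP1,PP2} treated classes of fields for which the perturbed motion escapes in a limiting direction. Drivas, Mailybaev and Raibekas \cite{DrM,DMR} allowed general angular dynamics, but replaced the Brownian noise by a regularization confined to a small ball; they observed in that setting that a periodic angular motion can prevent convergence. To the best of our knowledge, in all the cases solved so far at an isolated singularity, the selected solution either stays at the singularity or leaves it for good.

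We settle here the problem for generic homogeneous fields in the plane. Identify $\R^2$ with $\mathbb C$, fix $\alpha\in(0,1)$, and let
\begin{equation}\label{e:b}
b(r\e^{\ii\theta})=r^\alpha\big(f(\theta)+\ii g(\theta)\big)\e^{\ii\theta},
\end{equation}
where $f,g$ are smooth and $2\pi$-periodic. Our only assumption, which defines an open dense set of pairs $(f,g)$, is that
\begin{equation}\label{e:gen}
f(\theta)g'(\theta)\ne0\quad\text{whenever }g(\theta)=0.
\end{equation}
Each zero $\theta_j$ of $g$ gives an invariant ray. We call it \emph{outgoing} or \emph{incoming} according as $f(\theta_j)>0$ or $f(\theta_j)<0$, and \emph{stable} or \emph{unstable} according as $g'(\theta_j)<0$ or $g'(\theta_j)>0$.

Some cases behave as one expects from the works above. If there are stable outgoing rays, the limit chooses one of them at random. If there are no rays and the orbits spiral outwards, $X^\varepsilon$ follows a random spiral whose phase turns like $\ln\varepsilon$, and the limit may fail to exist.

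Our main result concerns the case when there are outgoing rays and all of them are unstable. The orbits that start near such a ray are loops from the origin to itself, and the outcome is governed by
\begin{equation}\label{e:gamma}
\gamma=\min\left\{\frac{g'(\theta_j)}{(1-\alpha)f(\theta_j)}:\ \theta_j\text{ outgoing}\right\}.
\end{equation}
If $\gamma\ge1$, the noise selects the constant solution. If $\gamma<1$, it selects a random solution which runs through infinitely many loops and vanishes on a set of dimension $\gamma$. The simplest example is $f=\cos\theta$, $g=\lambda\sin\theta$ with $\lambda>0$, for which $\gamma=\lambda/(1-\alpha)$. Together, Theorems \ref{T1} and \ref{T2} cover every field satisfying \eqref{e:gen}. We do not treat degenerate or inhomogeneous fields, nor dimensions $d\ge3$.

By scaling, the problem is one about the large-time behavior of $X^1$. We study it through Lamperti's time substitution \cite{Lam}, which turns the angular drift into an autonomous one, as in \cite{DrM}. When $\gamma\le1$, the excursions of $X^1$ have infinite mean duration, but finite mean duration in the new clock; null recurrence is handled by the same device in \cite{Ber}. Heavy tails created by noise near an unstable ray appear in the work of Herzog and Mattingly \cite{HM}, from which we borrow the idea of assembling a Lyapunov function sector by sector. The fact that long stays near an unstable state are governed by a density at zero is familiar from Bakhtin and Pajor-Gyulai \cite{BP}.

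Section 2 collects what we need about scaling and the deterministic flow. Section 3 introduces the time substitution and deals with the cases without loops. Section 4 is devoted to the recurrent regime.

\section{Background on scaling and the deterministic flow}

Set $H=1/(1-\alpha)$ and $\beta=(1+\alpha)/2$. The letters $c,C$ denote positive constants that may change from line to line. We write $X$ for the diffusion with $\varepsilon=1$, $\pr_x$ for its law started from $x$, and $\pr=\pr_0$. Paths carry the topology of locally uniform convergence. For real $n>0$, the process $X^{(n)}_t=n^{-H}X_{nt}$ satisfies
\[
X^{(n)}_t=X^{(n)}_0+\int_0^tb(X^{(n)}_s)\dd s+n^{-H}W_{nt}.
\]
Under $\pr$, it therefore has the law of $X^\varepsilon$ with $\varepsilon=n^{-\beta H}$. Since $H>1/2$, the last term tends to $0$ a.s. Gronwall's lemma and the Arzel\`a--Ascoli theorem give the following.

\begin{lemma}\label{L:lln}
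If $n^{-H}x_n\to x$, the laws of $X^{(n)}$ under $\pr_{x_n}$ are tight, and their limit points are carried by solutions of $\dot x=b(x)$ started from $x$. For a fixed starting point, $(X^{(n)})_{n\ge1}$ is a.s. relatively compact, and its limit points as $n\to\infty$ are solutions started from $0$. In particular $|X_t|=O(t^H)$ a.s.
\end{lemma}

Solutions are unique until they hit $0$. In the clock $\dd s=r^{\alpha-1}\dd t$, they obey
\[
\frac{\dd\ln r}{\dd s}=f(\theta),\qquad\frac{\dd\theta}{\dd s}=g(\theta).
\]
For a smooth periodic function $\Gamma$, the gauge $|x|_*=r\e^{\Gamma(\theta)}$ thus has logarithmic derivative $f+g\Gamma'$.

Suppose first that $g$ has zeros. On the arc between the two neighbors of $\theta_j$, assumption \eqref{e:gen} allows us to define smooth functions $\phi_j$ and $\chi_j$ by
\[
g\phi_j'=g'(\theta_j)\phi_j,\quad g\chi_j'=f-f(\theta_j),\quad\phi_j(\theta_j)=\chi_j(\theta_j)=0,\quad\phi_j'(\theta_j)=1.
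\]
In the clock $s$, the functions $\phi_j$ and $\tilde r=r\e^{-\chi_j}$ evolve exponentially, at rates $g'(\theta_j)$ and $f(\theta_j)$. Hence
\[
Z_j=\phi_j\,\tilde r^{-\lambda_j},\qquad\lambda_j=g'(\theta_j)/f(\theta_j),
\]
is a first integral, homogeneous of degree $-\lambda_j$. For each outgoing ray we introduce the cones $\C_j(a)=\{|\phi_j|\le a\}$. We fix $\delta>0$ so small that the $\C_j(2\delta)$ are disjoint and $f>0$ on them. We refer to $\C_j(\delta)$ as an \emph{inner cone} and to $\{\delta\le|\phi_j|\le2\delta\}$ as its \emph{collar}.

\begin{lemma}\label{L:gauge}
If $g$ has zeros, one can choose $\Gamma$ so that $f+g\Gamma'\le-c$ outside the inner cones.
\end{lemma}
\begin{proof}
Since $g$ takes both signs, there is a smooth $w>0$ with $\int_0^{2\pi}gw=0$. Take $\Gamma'=-Kgw$ with $K$ large, and note that outside the inner cones, $f<0$ wherever $g=0$.
\end{proof}

Suppose next that $g$ has no zeros, and set
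\[
\bar g=2\pi\Big/\int_0^{2\pi}\frac{\dd\theta}{g},\qquad\bar f=\frac{\bar g}{2\pi}\int_0^{2\pi}\frac fg\,\dd\theta.
\]
We then choose $\Gamma$ with $f+g\Gamma'=\bar f$. If $\bar f>0$, the \emph{phase}
\[
\Theta(x)=\int_0^\theta\frac{\bar g}{g}-\frac{\bar g}{\bar f}\ln|x|_*\pmod{2\pi}
\]
is a first integral. The solutions that start from $0$ and do not vanish for $t>0$ are the spirals $x_\vartheta$, $\vartheta\in\R/2\pi\mathbb Z$, where $x_\vartheta$ has phase $\vartheta$. The map $\vartheta\mapsto x_\vartheta$ is continuous and injective.

\section{A change of clock and the regimes without loops}

Consider the additive functional $A_t=\int_0^t|X_s|^{\alpha-1}\dd s$. Lemma \ref{L:lln} shows that $A_\infty=\infty$ a.s. In this clock, the generator of $X$ is
\[
\A=f\,r\partial_r+g\,\partial_\theta+\tfrac12r^{-2\beta}\big((r\partial_r)^2+\partial_\theta^2\big),
\]
so the noise fades at infinity. Let $G\ge0$ satisfy $\A G\le-cG$ in a domain bounded away from $0$, and let $S$ be a stopping time not exceeding the exit time from that domain. Then $G(X_{t\wedge S})$ is a supermartingale, and
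\begin{equation}\label{e:super}
\E_x\big(G(X_S);S<\infty\big)+c\,\E_x\int_0^SG(X_t)\dd A_t\le G(x).
\end{equation}

We first look near an unstable outgoing ray $\theta_j$. Write $Z=Z_j$ and
\[
\sigma=\tilde r^{-\lambda_j-\beta},\qquad\omega=f(\theta_j)(\lambda_j+\beta).
\]
The variable $\sigma$ measures the size of the future fluctuations of $Z$.

\begin{lemma}\label{L:loc}
On $\C_j(2\delta)\cap\{r\ge1\}$, every smooth function $G(Z,\sigma)$ satisfies
\[
\A G=\tfrac12\sigma^2\partial_Z^2G-\omega\sigma\partial_\sigma G+O\Big(r^{-\beta}\sum_{1\le k+l\le2}(|Z|+\sigma)^k\sigma^l\,|\partial_Z^k\partial_\sigma^lG|\Big).
\]
\end{lemma}
\begin{proof}
The drift annihilates $Z$ and maps $\sigma$ to $-\omega\sigma$. As $\sigma\phi_j=\tilde r^{-\beta}Z$, we have
\[
r^{-\beta}\partial_\theta Z=\sigma+O(r^{-\beta}|Z|),\qquad r^{-\beta}\,r\partial_rZ=O(r^{-\beta}|Z|).
\]
For $D=r\partial_r$ or $D=\partial_\theta$, we also have $r^{-2\beta}D^2Z=O(r^{-\beta}\sigma)$, $D\sigma=O(\sigma)$ and $D^2\sigma=O(\sigma)$. The chain rule gives the formula.
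\end{proof}

Let $\varphi_\sigma$ be the centered Gaussian density with variance $\sigma^2/2\omega$. Any convolution $G=(\Phi*\varphi_\sigma)(Z)$ solves $\frac12\sigma^2\partial_Z^2G=\omega\sigma\partial_\sigma G$. This equation also expresses the $\sigma$-derivatives through the $Z$-derivatives, so for such $G$,
\begin{equation}\label{e:heat}
\partial_Z^kG=O\big((|Z|+\sigma)^{-p-k}\big)\ \ (0\le k\le4)\quad\Longrightarrow\quad\A G=O\big(r^{-\beta}(|Z|+\sigma)^{-p}\big).
\end{equation}

We now build a global Lyapunov function, assuming that $g$ has zeros. Let $\lambda$ be the least $\lambda_j$ over the unstable outgoing rays ($\lambda=1$ if there are none), and call such a ray \emph{extremal} if $\lambda_j=\lambda$. Fix $0<\kappa<\min(\beta,\lambda)/4$ so small that $\lambda+2\kappa<\lambda_j$ for the other unstable outgoing rays. Set
\[
q=\lambda-3\kappa,\qquad p_j=\begin{cases}(\lambda-\kappa)/\lambda&\text{if $\theta_j$ is extremal,}\\(\lambda+2\kappa)/\lambda_j&\text{otherwise,}\end{cases}
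\]
so that $0<p_j<1$. Let $\zeta_j(\theta)$ be a smooth cutoff, equal to $1$ on $\C_j(\delta)$ and to $0$ off $\C_j(2\delta)$, and nonincreasing in $|\phi_j|$. Then $g\zeta_j'\le0$, because the ray is unstable. Define
\[
V_0=|x|_*^q,\qquad V_j=\tilde r^{-\kappa}\big(|\cdot|^{-p_j}*\varphi_\sigma\big)(Z_j),\qquad V=V_0+\sum_j\zeta_jV_j,
\]
where the sum runs over the unstable outgoing rays. For $r\ge1$, we have on $\C_j(2\delta)$
\begin{equation}\label{e:Vj}
V_j\asymp r^{-\kappa}(|Z_j|+\sigma)^{-p_j}\ge c\,r^{p_j\lambda_j-\kappa},
\end{equation}
and the last bound is sharp on the collar. The exponent $p_j\lambda_j-\kappa$ equals $\lambda-2\kappa$ for extremal rays and $\lambda+\kappa$ for the others.

\begin{lemma}\label{L:V}
For $r_0$ large enough, $\A V\le-cV$ at all points of $\{r\ge r_0\}$ outside the inner cones of the stable outgoing rays.
\end{lemma}
\begin{proof}
The convolution in $V_j$ satisfies the hypothesis of \eqref{e:heat} with $p=p_j$, and $\tilde r^{-\kappa}$ is a power of $\sigma$. Lemma \ref{L:loc} gives $\A V_j=(-\kappa f(\theta_j)+O(r^{-\beta}))V_j$. On the collar, $\partial_\theta V_j=O(V_j)$. Using $g\zeta_j'\le0$, we get for large $r$
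\[
\A(\zeta_jV_j)\le-c\,\zeta_jV_j+Cr^{\lambda+\kappa-2\beta},
\]
and the last term is $o(V_0)$. By Lemma \ref{L:gauge}, $\A V_0\le-cV_0$ outside the inner cones for large $r$. In the inner cone of an unstable ray, $\A V_0=O(V_0)=o(V_j)$ by \eqref{e:Vj}.
\end{proof}

This is enough to treat all the cases that are not left to Section 4.

\begin{theo}\label{T1}
\begin{enumerate}
\item[(i)] If there is a stable outgoing ray, then $X^\varepsilon$ converges in law to
\[
t\mapsto\big((1-\alpha)f(\theta_J)\,t\big)^H\e^{\ii\theta_J},
\]
where $\theta_J$ is a random stable outgoing ray. Each such ray has positive probability.
\item[(ii)] If $g$ has no zeros and $\bar f>0$, then $\Theta(X_t)$ has an a.s. limit $\Theta_\infty$. The distance between the laws of $X^\varepsilon$ and of $x_{\Theta_\infty-(\bar g/\beta\bar f)\ln\varepsilon}$ tends to $0$. Thus $X^\varepsilon$ converges in law if and only if $\Theta_\infty$ is uniform. Both alternatives occur, for every $\alpha$.
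\item[(iii)] If $g$ has no zeros and $\bar f\le0$, or if $g$ has zeros and no ray is outgoing, then $X^\varepsilon\to0$ in probability.
\end{enumerate}
\end{theo}

\begin{proof}
(i) For a stable outgoing ray, let $E_j$ be the event that $|X_t|\to\infty$ and $\arg X_t\to\theta_j$. If $r_1$ is large, the function
\[
G=\phi_j^2+4\delta^2(r_1/\tilde r)^\beta
\]
satisfies $\A G\le-cG$ on $\{|\phi_j|<2\delta,\ \tilde r>r_1\}$. It is at least $4\delta^2$ on the boundary of this domain, and at most $2\delta^2$ far out in $\C_j(\delta)$. By \eqref{e:super}, from such a far point $X$ never leaves the domain with probability at least $1/2$. On that event $G(X_t)$ converges and $\int G(X)\dd A<\infty$. Since $A_\infty=\infty$, the limit is $0$ and $E_j$ occurs.

By Girsanov's theorem, the far part of $\C_j(\delta)$ is reached with a probability that is bounded below on compact sets of starting points. Thus $\pr(E_j)>0$. Moreover, $\pr_x(\bigcup_jE_j)$ is bounded below on the union of the disc $\{r\le r_0\}$ and the inner cones of the stable outgoing rays. Lemma \ref{L:V}, \eqref{e:super} and $A_\infty=\infty$ show that $X$ visits this union at arbitrarily large times. L\'evy's zero-one law yields $\pr(\bigcup_jE_j)=1$.

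On $E_j$, It\^o's formula gives $|X_t|^{1-\alpha}\sim(1-\alpha)f(\theta_j)t$. So $X^{(n)}$ converges a.s. to the stated limit.

(ii) Now $G=|x|_*^{-\beta}$ satisfies $\A G\le-cG$ outside a disc of radius $r_1$. From a point $x$, this disc is hit with probability $O(|x|^{-\beta})$, and $X$ leaves every disc. It follows from \eqref{e:super} that a.s. $|X_t|\to\infty$ and $\int^\infty|X|^{-\beta}\dd A<\infty$. The drift annihilates $\Theta$, so the bracket and the finite variation part of $\Theta(X)$ are dominated by $C\int|X|^{-2\beta}\dd A$. Hence $\Theta(X_t)$ converges.

It\^o's formula for $|X|_*^{1-\alpha}$ gives $\liminf t^{-H}|X_t|>0$. By Lemma \ref{L:lln}, the limit points of $X^{(n)}$ are therefore spirals. Since
\[
\Theta(X^{(n)}_t)=\Theta(X_{nt})+(\bar g/\bar f)H\ln n
\]
and $H\ln n=-\beta^{-1}\ln\varepsilon$, the approximation follows, and so does the criterion for convergence.

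If $f$ and $g$ are constant, $\Theta_\infty$ is uniform by symmetry. For the other alternative, take $u,v\in(0,1)$ and consider
\[
\dd Y=(1+\ii u)|Y|^{\alpha-1}Y\,\dd t+\dd W^1+\ii v\,\dd W^2,\qquad Y_0=0.
\]
Then $X=\mathrm{Re}\,Y+\ii\,\mathrm{Im}\,Y/v$ is driven by a field of the type considered in (ii). The estimates above hold for $Y$, with $G=|y|^{-\beta}$ and the phase $\Theta'=\arg y-u\ln|y|$, uniformly in $u,v$. So once $|Y|$ is large, $\Theta'(Y)$ stays close to its current value with probability close to $1$, uniformly in $u,v$.

As $u,v\to0$, every weak limit point of $Y$ solves $\dd Y=|Y|^{\alpha-1}Y\dd t+\dd W^1$. For such a solution, $\int_0^t|\mathrm{Re}\,Y_s|^{\alpha-1}\dd s<\infty$ by the occupation times formula, and Gronwall's lemma gives $\mathrm{Im}\,Y=0$. The limit is thus a transient diffusion on the real axis. Consequently $\E(\e^{2\ii\Theta'_\infty})\to1$ as $u,v\to0$, where $\Theta'_\infty=\lim\Theta'(Y_t)$. For small fixed $u,v$, the quantity
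\[
\E\big(\e^{2\ii\Theta'(n^{-H}Y_n)}\big)=\e^{2\ii uH\ln n}\,\E\big(\e^{2\ii\Theta'(Y_n)}\big)
\]
has no limit as $n\to\infty$. As spirals do not vanish at time $1$, this rules out convergence in law.

(iii) The gauge $|x|_*$ is nonincreasing along solutions, so $0$ is the only solution started from $0$. Apply Lemma \ref{L:lln}.
\end{proof}

\section{On the recurrent regime}

From now on, there is at least one outgoing ray, and all the outgoing rays are unstable. The index \eqref{e:gamma} is then $\gamma=H\lambda$.

The two neighbors of an outgoing ray are stable, hence incoming. For $z\ne0$, the curve $\{Z_j=z\}$ is therefore an orbit which leaves the origin tangentially to $\theta_j$ and returns to it in finite time. We call the corresponding solution $\ell_{j,z}$ a \emph{loop}. If $\theta_j$ is extremal, homogeneity shows that this loop has diameter of order $|z|^{-1/\lambda}$ and duration
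\[
T_j(z)=T_j(\mathrm{sgn}\,z)\,|z|^{-1/\gamma}.
\]

Given positive weights $\bar c_j$ on the extremal rays, let $(l_k,j_k,z_k)$ be the atoms of a Poisson measure with intensity $\dd l\otimes\bar c_j\,\dd z$, where $l>0$ and $z\in\R$. If $\gamma<1$, then
\[
S(l)=\sum_{l_k\le l}T_{j_k}(z_k)
\]
is a stable subordinator of index $\gamma$. We define the \emph{loop process} by
\[
\mathcal X_t=\ell_{j_k,z_k}\big(t-S(l_k-)\big)\qquad\text{for }S(l_k-)\le t\le S(l_k),
\]
and $\mathcal X_t=0$ otherwise. It is continuous and solves $\dot x=b(x)$. Its law depends only on the ratios of the weights, so it is completely explicit when there is a single extremal ray.

To see $\mathcal X$ emerge, we need to understand the large excursions of $X$. Let $\tau$ be the hitting time of $\{r\le r_0\}$, and $\tau_R$ that of $\{r\ge R\}$. Lemma \ref{L:V} now holds on the whole of $\{r\ge r_0\}$. Since $V\ge cr^q$, it follows from \eqref{e:super} that $\tau<\infty$ a.s., and
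\begin{equation}\label{e:rough}
\E_x\int_0^\tau V(X)\dd A\le CV(x),\qquad\pr_x(\tau_R<\tau)\le CV(x)R^{-q}.
\end{equation}
We increase $r_0$ if necessary, so that $\A r^{1-\alpha}\ge cr^{1-\alpha}$ in the cones $\C_j(2\delta)$ for $r\ge r_0$.

\begin{lemma}\label{L:descent}
Assume $\gamma\le1$.
\begin{enumerate}
\item[(i)] For $|x|\le R$, we have $\E_x(\tau\wedge\tau_R)\le CR^{1-\alpha}$.
\item[(ii)] Let $n^{-H}x_n\to x\ne0$, where $x$ is not on an outgoing ray. The solution $x(\cdot)$ started from $x$ reaches $0$ at a finite time $T$. Under $\pr_{x_n}$, we have $\tau/n\to T$, and $n^{-H}X_{nt\wedge\tau}\to x(t\wedge T)$ uniformly in $t\ge0$, both in probability.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Note that $q<1-\alpha$. Off the interiors of the cones $\C_j(2\delta)$, we have $V=V_0\le CR^q$. For such $x$, \eqref{e:rough} gives
\[
\E_x(\tau\wedge\tau_R)=\E_x\int_0^{\tau\wedge\tau_R}|X|^{1-\alpha}\dd A\le CR^{1-\alpha-q}V(x)\le CR^{1-\alpha}.
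\]
From inside a cone, Dynkin's formula for $r^{1-\alpha}$ shows that the exit time from $\C_j(2\delta)\cap\{r_0<r<R\}$ has mean at most $CR^{1-\alpha}$. Conclude by the Markov property.

(ii) The angle of $x(\cdot)$ converges to an incoming ray. So $T<\infty$, and $x(t)$ lies outside the cones for $t$ close to $T$. Lemma \ref{L:lln} gives convergence up to any time less than $T$. From a point outside the cones with modulus at most $\eta'n^H$, the radius $\eta n^H$ is reached before $\tau$ with probability at most $C(\eta'/\eta)^q$, by \eqref{e:rough}. Moreover, $\tau\wedge\tau_{\eta n^H}$ has mean at most $C\eta^{1-\alpha}n$, by (i). Let $\eta'\to0$ and then $\eta\to0$.
\end{proof}

The bound \eqref{e:rough} misses the true order $R^{-\lambda}$ by a small power. The next lemma removes this loss. It says that the value of $Z_j$ carried by a large excursion is asymptotically uniform near $0$. We fix $\delta'>0$ such that $|Z_j|\ge4\delta'r^{-\lambda}$ on the collars of the extremal rays.

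\begin{lemma}\label{L:tail}
Assume $\gamma\le1$, and let $|x|=2r_0$.
\begin{enumerate}
\item[(i)] Uniformly in $x$, we have $\pr_x(\tau_R<\tau)\le CR^{-\lambda}$. If $\theta_j$ is outgoing but not extremal, then
\[
\pr_x\big(\tau_R<\tau,\ X_{\tau_R}\in\C_j(\delta)\big)\le CR^{-\lambda-\kappa}.
\]
\item[(ii)] If $\theta_j$ is extremal, there is a bounded function $c_j(x)>0$ such that, for every continuous $F$ supported in $(-2\delta',2\delta')$,
\[
\lim_{R\to\infty}R^\lambda\,\E_x\Big(F\big(R^\lambda Z_j(X_{\tau_R})\big);\ \tau_R<\tau,\ X_{\tau_R}\in\C_j(\delta)\Big)=c_j(x)\int F.
\]
\item[(iii)] If $\gamma<1$, then $\E_x(\tau\wedge\tau_R)\le CR^{1-\alpha-\lambda}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\theta_j$ be extremal and $F$ smooth with support in $[-K,K]$. Put
\[
z=R^{-\lambda},\qquad F_z=z^{-1}F(\cdot/z),\qquad G_z=(F_z*\varphi_\sigma)(Z),\qquad U_z=\zeta_jG_z.
\]
We claim that $\partial_Z^kG_z=O((|Z|+\sigma)^{-1-k})$ uniformly in $z$. If $z\ge\sigma$ and $|Z|\le2Kz$, this follows by differentiating $F_z$. Otherwise, differentiate $\varphi_\sigma$, and use
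\[
\varphi_\sigma^{(k)}(w)=O\big((|w|+\sigma)^{-1-k}\big),\qquad|Z-w|+\sigma\ge c(|Z|+\sigma)\ \text{ for }|w|\le Kz.
\]
By \eqref{e:heat} and \eqref{e:Vj},
\[
|\A G_z|\le Cr^{-\beta}(|Z|+\sigma)^{-1}\le Cr^{\kappa-\beta}\sigma^{p_j-1}V_j\le CV_j,
\]
because $\kappa+(1-p_j)(\lambda+\beta)=2\kappa+\kappa\beta/\lambda<\beta$. The second order part of $\A$, acting on the cutoff, contributes $O(r^{\lambda-2\beta})=O(V_0)$ on the collar. Therefore, uniformly in $z$,
\begin{equation}\label{e:AU}
\A U_z=g\zeta_j'G_z+O(V)\qquad\text{on }\{r\ge r_0\}.
\end{equation}
On the circle $\{r=R\}$, we have $\sigma/z=O(R^{-\beta})$, so
\begin{equation}\label{e:UR}
U_z=\zeta_jR^\lambda\big(F(R^\lambda Z)+O(R^{-\beta})\big).
\end{equation}
Finally, Dynkin's formula reads
\begin{equation}\label{e:dynkin}
\E_x\big(U_z(X_{\tau_R});\tau_R<\tau\big)=U_z(x)-\E_x\big(U_z(X_\tau);\tau<\tau_R\big)+\E_x\int_0^{\tau\wedge\tau_R}\A U_z(X)\dd A.
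\end{equation}

(i) Choose $F\ge0$ such that $F(R^\lambda Z)\ge1$ on $\C_j(\delta)\cap\{r=R\}$. Since $g\zeta_j'G_z\le0$, we see from \eqref{e:AU} and \eqref{e:rough} that the right side of \eqref{e:dynkin} is bounded above. By \eqref{e:UR}, the probability of reaching radius $R$ before $\tau$ at a point of $\C_j(\delta)$ is $O(R^{-\lambda})$. For a non-extremal ray it is $O(R^{-\lambda-\kappa})$, by \eqref{e:super} and \eqref{e:Vj}.

A solution started from the unit circle outside the inner cones never enters them, and its gauge decreases. It thus stays in a disc of radius $L/2$, for some fixed $L>2$. By Lemma \ref{L:descent}(ii) and compactness, $\pr_y(\tau_{LR}<\tau)\to0$ as $R\to\infty$, uniformly over the points $y$ of modulus $R$ outside the inner cones. So $a(R)=\sup_{|x|=2r_0}\pr_x(\tau_R<\tau)$ satisfies
\[
a(LR)\le CR^{-\lambda}+o(1)\,a(R),
\]
which gives $a(R)=O(R^{-\lambda})$.

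(ii) By (i), we may assume that $F$ is smooth. For this part, let $x$ be any point with $|x|>r_0$. On the part of the collar where $r\le R$, we have $|Z|\ge4\delta'z$ and $|Z|\ge c\sigma r^\beta$. Hence
\[
|G_z|\le C\sigma^{-1}\exp(-cr^{2\beta})\le C
\]
there, and \eqref{e:AU} gives $|\A U_z|\le CV$ on $\{r_0\le r\le R\}$. As $z\to0$, the function $U_z$ and its derivatives converge locally uniformly to those of $(\int F)\Psi$, where $\Psi=\zeta_j\varphi_\sigma(Z)$. By \eqref{e:rough} and dominated convergence, \eqref{e:dynkin} tends to $c_j(x)\int F$, with
\[
c_j(x)=\Psi(x)-\E_x\big(\Psi(X_\tau)\big)+\E_x\int_0^\tau\A\Psi(X)\dd A=\Psi(x)+O(V(x)).
\]
The error term in \eqref{e:UR} contributes $O(R^{\lambda-\beta-q})=o(1)$, by \eqref{e:rough}. The main term vanishes on the collar. This proves the convergence.

On the ray itself, $\Psi\asymp\sigma^{-1}$ while $V=o(\sigma^{-1})$. So $c_j\ge1$ on some closed ball $B$ far out on the ray. Taking $F\ge0$, the Markov property and Fatou's lemma yield
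\[
c_j(x)\ge\pr_x(X\text{ hits $B$ before }\tau)>0.
\]

(iii) Split the time interval at the hitting times of dyadic circles. By (i) and Lemma \ref{L:descent}(i), the mean is at most
\[
C+C\sum_{1\le2^k\le R}2^{-k\lambda}\,2^{k(1-\alpha)},
\]
and $\lambda<1-\alpha$.
\end{proof}

We can now identify the zero-noise limit.

\begin{theo}\label{T2}
Suppose that there is at least one outgoing ray, and that all the outgoing rays are unstable.
\begin{enumerate}
\item[(i)] If $\gamma<1$, there are weights $\bar c_j>0$ on the extremal rays such that $X^\varepsilon$ converges in law to the loop process $\mathcal X$.
\item[(ii)] If $\gamma\ge1$, then $X^\varepsilon\to0$ in probability.
\end{enumerate}
\end{theo}

\begin{proof}
Let $s_0=\tau_{2r_0}$, and let $s_{k+1}$ be the first time at which $X$ reaches radius $2r_0$ after having visited $\{r\le r_0\}$ since time $s_k$. The path on $[s_k,s_{k+1}]$ is the $k$-th \emph{cycle}. It consists of an outer part, which ends on the circle $\{r=r_0\}$, and an inner part, whose duration has bounded mean. We write $N(t)$ for the number of cycles begun by time $t$.

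Harnack's inequality in the disc $\{r<2r_0\}$ shows that the chain $(X_{s_k})$ satisfies Doeblin's condition. Let $\pi$ be its stationary law. For $\gamma\le1$, we put $\bar c_j=\int c_j\,\dd\pi$.

\medskip\noindent\emph{Large cycles.} Assume $\gamma\le1$. Fix $\eta>0$ and let $R=\eta n^H$. We say that a cycle has \emph{mark} $(j,z)$ if it reaches radius $R$, and first does so at a point $y\in\C_j(\delta)$, with $\theta_j$ extremal and
\[
z=n^\gamma Z_j(y),\qquad|z|\le\delta'\eta^{-\lambda}.
\]
By Lemma \ref{L:tail}, $n^\gamma$ times the conditional law of the mark, given the past and $X_{s_k}=x$, has bounded mass and converges weakly to $c_j(x)\dd z$. The law of $X_{s_k}$ converges to $\pi$ in total variation. By bounded convergence and the ergodic theorem, the sum of these conditional laws over $k\le ln^\gamma$ thus converges in probability to $l\,\bar c_j\dd z$, for every $l>0$.

It follows that the point process of the triples $(k/n^\gamma,j,z)$ converges in law to a Poisson measure with intensity $\dd l\otimes\bar c_j\dd z$, restricted to $|z|\le\delta'\eta^{-\lambda}$. Indeed, let $h_k\ge0$ be the value at the $k$-th triple of a test function, continuous in $z$ and a compactly supported step function in $l$, with $h_k=0$ for an unmarked cycle. Then
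\[
\prod_k\frac{\e^{-h_k}}{\E(\e^{-h_k}\mid\mathcal F_{s_k})}
\]
has mean $1$. Its denominator is bounded away from $0$ and converges in probability to the Poisson Laplace functional. This is the classical criterion of \cite{DR}.

Call the portion of a marked cycle between radius $R$ and the end of its outer part a \emph{main arc}. The limiting marks are a.s. nonzero. So, by the strong Markov property and Lemma \ref{L:descent}(ii), the rescaled main arcs of the first $ln^\gamma$ cycles converge in law, jointly with their durations. The limit is the list of the loops $\ell_{j_k,z_k}$ with $l_k\le l$ and $|z_k|\le\delta'\eta^{-\lambda}$, each deprived of its initial segment inside the disc of radius $\eta$.

\medskip\noindent(i) Let $\gamma<1$, and consider the first $ln^\gamma$ cycles. By Lemma \ref{L:tail}(i), the number of those that reach radius $R$ is tight, and with probability tending to $1$ none does so in a non-extremal inner cone. The remaining unmarked ones reach it at a point $y$ such that $y/R$ lies in a fixed compact set disjoint from the outgoing rays. Lemma \ref{L:descent}(ii) provides a constant $L'\ge1$, independent of $\eta$, such that with probability tending to $1$ they all stay in the disc of radius $L'R$.

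On this event, $|X^{(n)}|\le L'\eta$ outside the main arcs. The total time spent outside the main arcs is then at most $s_0$, plus the durations of the inner parts, plus the sum over the cycles of $\tau\wedge\tau_{L'R}$. By Lemma \ref{L:tail}(iii), the mean of this bound, divided by $n$, is at most
\[
Cl\,n^{\gamma-1}\big(1+(\eta n^H)^{1-\alpha-\lambda}\big)=Cl\,\eta^{1-\alpha-\lambda}+o(1).
\]

The loop process has the same structure on $[0,S(l)]$. Outside the truncated loops listed above, its modulus is $O(\eta)$, and the time it spends there tends to $0$ with $\eta$.

Couple the two finite lists of arcs by Skorokhod's representation. Then $X^{(n)}$ and $\mathcal X$ run through asymptotically the same arcs in the same order. These arcs are separated by stretches of height $O(\eta)$, whose total duration is small in probability when $\eta$ is small. Now $\mathcal X$ is uniformly continuous on compact intervals, and $S(l)\to\infty$. Letting $n\to\infty$, then $\eta\to0$, then $l\to\infty$, we obtain the convergence in law of $X^{(n)}$ to $\mathcal X$.

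\medskip\noindent(ii) Suppose first that $\gamma>1$. We may then choose $\kappa$ so that $qH>1$. Conditionally on the past, each inner part lasts at least some fixed positive time with probability at least $1/2$. Hence $N(nt)\le Cn$ with probability tending to $1$. By \eqref{e:rough}, the probability that one of the first $Cn$ cycles reaches radius $\eta n^H$ is $O(n^{1-qH})$, which tends to $0$.

Suppose finally that $\gamma=1$. Then $\int^\infty T_j(z)\dd z=\infty$, so $\sum_{l_k\le l}T_{j_k}(z_k)=\infty$ a.s. for every $l>0$. The total duration of the truncated loops therefore increases to $\infty$ as $\eta\to0$. The convergence of the main arcs gives $\pr(N(nt)>ln)\to0$ for all $l,t>0$. By Lemma \ref{L:tail}(i),
\[
\limsup_{n\to\infty}\pr\Big(\sup_{s\le t}|X^{(n)}_s|\ge\eta\Big)\le Cl\,\eta^{-\lambda},
\]
and we let $l\to0$.
\end{proof}

The proof also gives a limit theorem of Darling--Kac type for the time spent near the singularity. Let $m$ denote the mean occupation measure of a cycle started from $\pi$. It is finite on compact sets, by \eqref{e:rough}.

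\begin{cor}
Assume $\gamma<1$. For every bounded measurable $h\ge0$ with compact support, $n^{-\gamma}\int_0^nh(X_t)\dd t$ converges in law to
\[
\Big(\int h\,\dd m\Big)\inf\{l:S(l)>1\},
\]
which is a multiple of a Mittag-Leffler variable with parameter $\gamma$.
\end{cor}
\begin{proof}
The proof of Theorem \ref{T2}(i) shows that $n^{-1}s_{\lfloor ln^\gamma\rfloor}$ converges in law to $S(l)$. So $n^{-\gamma}N(n)$ converges in law to $\inf\{l:S(l)>1\}$. By the ergodic theorem for the sequence of cycles, $\int_0^nh(X_t)\dd t/N(n)\to\int h\,\dd m$ a.s.
\end{proof}

\begin{rem}
\begin{enumerate}
\item[(i)] The zero set of $\mathcal X$ is the closed range of $S$. It has Hausdorff dimension $\gamma$, and its last point before time $1$ has the beta law with parameters $(\gamma,1-\gamma)$.
\item[(ii)] The class of fields \eqref{e:b}--\eqref{e:gen} is invariant under linear changes of coordinates. Theorems \ref{T1} and \ref{T2} thus also cover a noise with any constant nondegenerate covariance matrix. In the recurrent regime with a single extremal ray, the limit does not depend on this matrix.
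\end{enumerate}
\end{rem}

\end{document}
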